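\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\SS{{\mathbb S}}
\def\TT{{\mathbb T}}
\def\Ric{{\mathrm{Ric}}}
\def\Rm{{\mathrm{Rm}}}
\def\LL{{\mathcal L}}
\def\DD{{\mathcal D}}
\def\ZZ{{\mathcal Z}}
\def\eps{\varepsilon}

\title{Torus Symmetry of Collapsed Ancient Ricci Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a simply connected ancient Ricci flow with bounded nonnegative curvature operator, whose almost flat part is modeled on a flat cylinder $\RR^{n-k}\times\TT^k$, is invariant under an action of the torus $\TT^k$. This holds in every dimension, for compact and noncompact solutions, and with no assumption on the rate of convergence. It applies in particular to steady Ricci solitons, for which the three--dimensional case is due to Lai.
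\end{abstract}

\maketitle

\centerline{\bf AMS subject classification: 53E20, 53C24, 53C25}

\section{Introduction}

A family of complete metrics $g(t)$ on a connected manifold $M^n$ is an {\em ancient Ricci flow} if it satisfies
$$
\frac{\partial}{\partial t}\,g(t)=-2\,\Ric_{g(t)}
$$
for all $t\le 0$. These flows serve as models for singularities, and their classification usually begins by showing that they are symmetric. Catino, Mantegazza and Mazzieri~\cite{cmm} proved that, for $n\ge4$, the locally conformally flat ones are rotationally symmetric, starting from the fact that their curvature operator is nonnegative. Nonnegative curvature alone does not force rotational symmetry. This is shown by Fateev's flows on $\SS^3$~\cite{fateev,bkn}, by Lai's flying wings~\cite{laiwing}, and by the higher dimensional examples in~\cite{bbll,cll,lp}. However, in all these constructions a continuous symmetry is imposed in advance, and one would like to know whether it is forced.

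For noncollapsed solutions a great deal is known. In dimension three, rotational symmetry is due to Brendle~\cite{bre13,bre20} and to Brendle, Daskalopoulos and Sesum~\cite{bds}. For higher dimensions we refer to Brendle and Naff~\cite{brenaff} and to the recent works~\cite{bamlai,fang}. The collapsed case is less understood. Compact ancient surfaces were classified in~\cite{dhs}, and Lai~\cite{lai} proved that three--dimensional flying wings are $O(2)$--symmetric, as conjectured by Hamilton and Cao. Her theorem is the closest to ours. Its proof uses both the soliton equation and the Anderson--Chow estimate, which is special to dimension three.

Here we obtain a symmetry theorem for collapsed flows in all dimensions. From now on, an {\em ancient solution} is a nonflat ancient Ricci flow with bounded nonnegative curvature operator. A {\em flat limit} of it is a smooth pointed limit of a sequence $(M,g(t_i),x_i)$ along which the scalar curvature $R(x_i,t_i)$ tends to zero. We will see that such limits always exist, and are complete flat manifolds of dimension $n$. For a solution which is noncollapsed at all scales the only one is $\RR^n$. For Hamilton's cigar it is $\RR\times\SS^1$, and for a three--dimensional flying wing it is $\RR^2\times\SS^1$.

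\begin{teo}\label{main}
Let $(M^n,g(t))$ be a simply connected ancient solution whose flat limits are all isometric to the same manifold $F$. Then $F=\RR^{n-k}\times\TT^k$ for a flat torus $\TT^k$, $k\ge0$, and there is an effective action of $\TT^k$ on $M$ which is isometric for every $g(t)$.
\end{teo}

No rate of convergence is required, and nothing is assumed about the region where the curvature is not small. The geometry at the scale $\sqrt{|t|}$ is also left free: it may contain shrinking spheres, and the tori may be twisted over them.

The theorem follows from a more general statement, Theorem~\ref{loops}: any continuous family of geodesic loops of bounded length in the almost flat region is asymptotic to the orbits of an isometric circle action. When the curvature decays exponentially, it is enough to look at a single point.

\begin{teo}\label{onepoint}
Let $(M^n,g(t))$ be an ancient solution and let $x_0\in M$. Suppose that $R(x_0,t)\le Ce^{ct}$ for some $C,c>0$, and that $(M,g(t),x_0)$ converges to a flat cylinder $\RR^{n-k}\times\TT^k$ as $t\to-\infty$. Then there is an effective action of $\TT^k$ on $M$ which is isometric for every $g(t)$.
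\end{teo}

The proof has three steps. First, we turn short loops into vector fields which are Killing up to a high power of the inverse curvature scale. This is a quantitative form of the approximate symmetry of Cheeger, Fukaya and Gromov~\cite{cfg}, and it uses the interpolating vector fields of averaging theory, see~\cite{gelvie}. Second, we show that these fields have no monodromy, by extending the covering space of short loops across the points whose curvature never becomes small. Third, we correct them to exact Killing fields. As in~\cite{bre13,bre20,lai}, the correction is made with the heat equation for vector fields, and following Brendle we use the Ricci tensor as a barrier for the Lichnerowicz equation. The new ingredients of this step are Lemmas~\ref{barrier} and~\ref{liouville}, which make a description of the curved region unnecessary.

A complete manifold $(M^n,g)$ is a {\em steady gradient Ricci soliton} if $\Ric=\nabla^2f$ for some function $f$. Since $R+|\nabla f|^2$ is constant, a nonflat one with nonnegative curvature operator generates an ancient solution, and we get the following consequence.

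\begin{cor}\label{corsteady}
Let $(M^n,g)$ be a simply connected, nonflat, steady gradient Ricci soliton with nonnegative curvature operator. Suppose that there is a flat cylinder $\RR^{n-k}\times\TT^k$ to which $(M,g,x_i)$ converges whenever $R(x_i)\to0$. Then $\TT^k$ acts effectively and isometrically on $(M,g)$.
\end{cor}

For three--dimensional flying wings the hypothesis is~\cite[Theorem~1.5]{lai}, so in that case we recover Lai's circle action. Theorem~\ref{main} also restricts the flat manifolds that can occur.

\begin{cor}\label{corrank}
If, in Theorem~\ref{main}, the sectional curvature is positive, then $k\le (n+1)/2$. If moreover $M$ is noncompact, then $k\le n/2$.
\end{cor}

We do not claim that every collapsed ancient solution satisfies our hypotheses: collapse along loops whose length is unbounded as $t\to-\infty$ is not covered. We also do not obtain the reflection contained in Lai's group $O(2)$.

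\section{Notations and preliminaries}

Our sign conventions are those of~\cite{cmm}, so that $R_{ijij}>0$ on the sphere. We write $d_t$ and $B_t(x,\rho)$ for distances and balls of $g(t)$. The constants $C,c>0$ may depend on the solution and on the objects already fixed, but not on the point or the time.

We normalize every ancient solution so that $R\le1$. Then $0\le2\,\Ric\le R\,g$, the strong maximum principle gives $R>0$, and Shi's estimates bound all derivatives of the curvature. For $s<t$ we have $d_t\le d_s\le d_t+C(t-s)$, see~\cite[Lemma~8.3]{perel}. Hamilton's Harnack inequality~\cite{hamharn} states that $\partial_tR+2\langle\nabla R,v\rangle+2\,\Ric(v,v)\ge0$ for every vector $v$. Taking $v=-\nabla R/R$, and then integrating, we get
\begin{align}
\partial_t\log R&\ge|\nabla\log R|^2,\label{harn}\\
R(y,s)&\le R(x,t)\,\exp\Big(\frac{d_s^2(x,y)}{4(t-s)}\Big)\qquad\text{for } s<t.\label{harnint}
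\end{align}
In particular $R$ is nondecreasing in time, and we set
$$
R_\infty(x)=\lim_{t\to-\infty}R(x,t),\qquad \DD_\eps=\{(x,t)\,:\,R(x,t)<\eps\}.
$$

The {\em curvature scale} is
$$
r(x,t)=\sup\{\rho>0\,:\,R(\cdot,t)\le\rho^{-2}\text{ on }B_t(x,\rho)\}.
$$
It is $1$--Lipschitz in space and nonincreasing in time, and $1\le r\le R^{-1/2}$. Shi's local estimates give $|\nabla^l\Rm|\le C_l\,r^{-2-l}$. If $d_t(x,y)\le\rho$ and $0<\tau\le1$, then~\eqref{harnint} yields $R(y,t)\le C\tau+R(x,t)e^{\rho^2/\tau}$. Hence, along any sequence of points in space--time, $R\to0$ if and only if $r\to\infty$.

A {\em loop} at $(x,t)$ is a nonzero vector $v\in T_xM$ such that $\exp_xv=x$ for the metric $g(t)$.

\begin{lemma}\label{inj}
There is $\iota\in(0,1/2]$ such that every $g(t)$ has injectivity radius at least $\iota$.
\end{lemma}

\begin{proof}
The injectivity radius of $g(0)$ is positive. For noncompact manifolds with bounded nonnegative curvature this is a theorem of Sharafutdinov~\cite{shar}. Since the conjugate radius is always larger than $4$, it is enough to show that a loop $v$ at $(x,s)$ with $|v|\le1$ gives a loop at $(x,0)$ which is not longer.

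Pull back the flow to the ball of radius $4$ in $T_xM$ by the exponential map of $g(s)$. For $s\le t\le\min\{s+1,0\}$ we have $e^{-1}g(s)\le g(t)\le g(s)$. So the distinct points $0$ and $v$ are joined inside this ball by a $g(t)$--geodesic of length at most $|v|$, which projects to a loop at $(x,t)$. Now iterate.
\end{proof}

By Hamilton's compactness theorem~\cite{hamcomp}, every sequence of pointed flows $(M,g(t_i+t),x_i)$ therefore has a smoothly convergent subsequence. If $R(x_i,t_i)\to0$, the limit is flat. The next lemma shows, in particular, that such sequences exist.

\begin{lemma}\label{capacity}
We have $R_\infty=0$ almost everywhere. Moreover, for every $\eps>0$, the open set $U=\{R_\infty<\eps\}$ meets each connected open subset of $M$ in a connected set.
\end{lemma}

\begin{proof}
Let $u_s=\chi(R(\cdot,s))$, where $\chi:\RR\to[0,1]$ is smooth, vanishes below $\eps/2$ and equals $1$ above $\eps$. Then $u_s=1$ on $M\setminus U$. On the support of $u_s$, the integral $I=\int_s^0R\,dt$ is at least $\eps|s|/2$. Since $g(0)\ge e^{-I}g(s)$ and $dV_0=e^{-I}dV_s$, for every bounded set $Q$ we obtain
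$$
\int_Q\big(u_s+|du_s|_{g(0)}\big)\,dV_0\le Ce^{-\eps|s|/4}\,\mathrm{Vol}_{g(s)}(Q)\le Ce^{-\eps|s|/4}(1+|s|)^n ,
$$
where we used the distance distortion bound and volume comparison. The right--hand side tends to zero as $s\to-\infty$.

Let $Q$ be a box in a coordinate chart, foliated by parallel segments. Along a segment which meets $M\setminus U$, the integral of $u_s+|du_s|_{g(0)}$ is bounded below independently of $s$. Hence almost every segment lies in $U$. It follows that $M\setminus U$ has measure zero for every $\eps$. It also follows that two points of $U$ in a coordinate ball can be joined in $U$ within that ball, using a small translate of the segment between them. This gives both assertions.
\end{proof}

Let $\nu_{x,t;s}$ be the conjugate heat kernel measure based at $(x,t)$, at time $s<t$. It is a probability measure with Gaussian decay, and $\frac{d}{ds}\int u\,d\nu_{x,t;s}=\int(\partial_s-\Delta)u\,d\nu_{x,t;s}$ for functions which, with their derivatives, grow at most polynomially.

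\begin{lemma}\label{tail}
For every $p\ge2$ and $s<t$,
$$
\int_M r(\cdot,s)^{-p}\,d\nu_{x,t;s}\le C_p\,\big(r(x,t)^2+t-s\big)^{-p/2}.
$$
\end{lemma}

\begin{proof}
Let $\tau=t-s$ and let $\ell(y,\tau)$ be the reduced distance from $(x,t)$. We use the following inequalities of Perelman, see~\cite[Sections~7 and~11]{perel} and~\cite{ye}, the first of which holds in the sense of distributions:
$$
(\partial_\tau+\Delta)\ell\le\frac{n/2-\ell}{\tau},\qquad
|\nabla\ell|^2+R\le\frac{C\ell}{\tau},\qquad
\frac{d_s^2(x,y)}{\tau}\le C\big(1+\ell(x,\tau)+\ell(y,\tau)\big).
$$
The first two give $(\partial_\tau+\Delta)\ell^p\le(C_p-\ell^p)/\tau$. Since $\int\ell^p\,d\nu_{x,t;s}$ is bounded as $\tau\to0$, it follows that $\int\ell^p\,d\nu_{x,t;s}\le C_p$ for all $\tau$. So it suffices to prove
\begin{equation}\label{rl}
r(y,s)^{-1}\le C\,\big(1+\ell(y,\tau)\big)\big(r(x,t)^2+\tau\big)^{-1/2}.
\end{equation}
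By the second inequality, $R\le C(1+\ell(y,\tau))/\tau$ on $B_s(y,\sqrt\tau)$, hence $r(y,s)^{-2}\le C(1+\ell(y,\tau))/\tau$. This gives~\eqref{rl} when $\tau\ge r(x,t)^2$. If $\tau\le r(x,t)^2$, the constant path shows that $\ell(x,\tau)\le1$. Then, by the third inequality,
$$
\frac{r(x,t)}{r(y,s)}\le\frac{r(x,s)}{r(y,s)}\le1+\frac{d_s(x,y)}{r(y,s)}\le C\big(1+\ell(y,\tau)\big),
$$
and~\eqref{rl} holds again.
\end{proof}

We will consider vector fields solving
\begin{equation}\label{vec}
\partial_tY=\Delta Y+\Ric(Y).
\end{equation}
The norm of such a field is a subsolution of the heat equation. If $h=\LL_Yg$, then $\Delta Y+\Ric(Y)=\mathrm{div}\,h-\frac12\nabla\,\mathrm{tr}\,h$, and $h$ solves the parabolic Lichnerowicz equation, see~\cite{bre20}. In evolving orthonormal frames this equation reads
\begin{equation}\label{lich}
(\partial_t-\Delta)h=2\,\Rm(h),\qquad \Rm(h)_{ij}=R_{ikjl}h_{kl}.
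\end{equation}
The Ricci tensor is a solution. Since the sectional curvature is nonnegative, $h\ge0$ implies $\Rm(h)\ge0$, so the comparison principle holds for bounded sub-- and supersolutions.

\begin{lemma}\label{barrier}
There is a constant $C_*$ with the following property. If a bounded solution $h$ of~\eqref{lich} on $M\times(-\infty,0]$ satisfies $h\le a\,r^{-3}g$ for some $a\ge0$, then $h\le C_*\,a\,\Ric$.
\end{lemma}

\begin{proof}
Fix $s<0$ and let $u$ be the bounded solution of the heat equation with $u(\cdot,s)=r(\cdot,s)^{-3}$. By Lemma~\ref{tail}, $u\le C_3(1+t-s)^{-3/2}$. Set
$$
B=u\,g+\beta(t)\,\Ric,\qquad \beta(t)=2C_3\int_0^{t-s}(1+\tau)^{-3/2}\,d\tau\le4C_3 .
$$
As $\Rm(g)=\Ric$, we have $(\partial_t-\Delta)B-2\,\Rm(B)=(\beta'-2u)\Ric\ge0$. Hence $h\le aB$ for $t\ge s$, and we let $s\to-\infty$.
\end{proof}

We also need Hamilton's strong maximum principle, see~\cite{ham4} and~\cite[Chapter~12]{chow}. If $H\ge0$ solves~\eqref{lich}, then $\ker H(t)$ is a parallel subbundle for every $t$, and in evolving frames it is nonincreasing in $t$. On a time interval where it is constant, the universal cover splits accordingly as a product of Ricci flows. By uniqueness~\cite{chenzhu}, such a splitting persists at all later times.

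\begin{lemma}\label{eternal}
Let $(N^n,g(t))$, $t\in\RR$, be a complete Ricci flow with nonnegative curvature operator. Suppose that $R$ attains a positive space--time maximum $\rho$ at time $0$. Then the universal cover of $(N,g(0))$ is $\RR^{n-m}\times N_1$, where $N_1$ is diffeomorphic to $\RR^m$, $m\ge2$, and $R=\rho$ at exactly one point of $N_1$. If $m=2$, then $N_1$ is a cigar.
\end{lemma}

\begin{proof}
Splitting off the kernel of $\Ric$, we get a simply connected factor $N_1$ with $\Ric>0$. By the rigidity case of the Harnack inequality~\cite{hameter}, in the form given in~\cite{breharn} for positive Ricci curvature, $N_1$ is a steady gradient soliton. Since $\nabla R=-2\,\Ric(\nabla f)$, a maximum point of $R$ is a critical point of the strictly convex potential $f$. So there is only one, and $N_1$ is diffeomorphic to $\RR^m$. The last assertion is proved in~\cite{hamsurf}.
\end{proof}

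\section{Proof of Theorem~\ref{main}}

A {\em system of loops} is a set $\ZZ\subset TM\times(-\infty,0]$ of loops, all of length at most some $L$, such that the base point map is a surjective covering $\ZZ\to\DD_\eps$ for some $\eps>0$. A system with one sheet is a {\em loop field}. In other words, a loop field is a bounded, continuous, nowhere zero vector field $Z$ on $\DD_\eps$ with $\exp_xZ(x,t)=x$. We will deduce Theorem~\ref{main} from the following result.

\begin{teo}\label{loops}
Let $(M^n,g(t))$ be an ancient solution.
\begin{enumerate}
\item For every loop field $Z$ there is a nonzero, time--independent vector field $Y$ on $M$ which is Killing for every $g(t)$, whose time--one map is the identity, and which satisfies $|Y-Z|+|\nabla Y|\le C/r$ on $\DD_\eps$.
\item If $M$ is simply connected, every system of loops is a disjoint union of loop fields.
\end{enumerate}
\end{teo}

\subsection*{Approximate Killing fields}
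Let $\ZZ$ be a system of loops, and let $v\in\ZZ$ be based at a point $(x,t)$ where $r=r(x,t)$ is large. The map $\pi=\exp_x$ is a local diffeomorphism from the ball of radius $r/2$ in $T_xM$ into $\{R(\cdot,t)<\eps\}$, and we pull back the flow by it. Since the ball is simply connected, $v$ extends to a continuous field $Z$ on it whose values are lifts of elements of $\ZZ$. On the ball of radius $r/4$ define
$$
\gamma(y)=\exp_yZ(y).
$$
Then $\pi\circ\gamma=\pi$, so $\gamma$ is a smooth local isometry of all the pulled back metrics. As the fibers of $\pi$ are discrete, the same formula at nearby times gives the same map $\gamma$.

Rescale lengths by $\delta=1/r$ and time by $\delta^2$, and call $\tilde g$ the resulting metric. In the linear coordinates of $T_xM$, it is uniformly equivalent to the Euclidean metric, and $\tilde g$ and its time derivative are bounded in every $C^l$ norm. We write $O(\delta^q)$ for a quantity whose $C^l$ norm, on a smaller ball of fixed radius, is at most $C_l\delta^q$ for every $l$.

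The difference $w=\gamma-\mathrm{id}$ satisfies $|w|\le C\delta$. The transformation law of the Christoffel symbols under the isometry $\gamma$ gives $|\partial^2w|\le C(|w|+|\partial w|)$. By interior interpolation, and then by differentiating this law, we obtain
\begin{equation}\label{gamma}
\gamma=\mathrm{id}+O(\delta).
\end{equation}
In particular, in the original scale and where $r$ is large,
\begin{equation}\label{sep}
|\nabla Z|\le C/r\qquad\text{and}\qquad|Z-Z'|\ge2\iota
\end{equation}
for distinct local sections $Z,Z'$ of $\ZZ$. The second inequality holds because the fibers of $\pi$ are $2\iota$--separated and, by Rauch's theorem, $\pi^*g(t)$ is not larger than the Euclidean metric.

We denote by $\Phi^X$ the time--one map of a vector field $X$. If $X$ depends on $t$, the map is taken with $t$ frozen.

\begin{lemma}\label{approx}
Let $Z$ be a loop field. There is a smooth vector field $X$ on $M\times(-\infty,0]$, bounded with all its spatial derivatives, such that $|X-Z|+|\nabla X|\le C/r$ on $\DD_\eps$ and, everywhere,
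$$
|\LL_Xg|+|\nabla\LL_Xg|+|\partial_tX|+d_t\big(\Phi^X(x),x\big)\le C\,r^{-20}.
$$
\end{lemma}

\begin{proof}
Let $c_0,\dots,c_{20}$ be the numbers such that $\sum_jc_jP(j)=P'(0)$ for every polynomial $P$ of degree at most $20$. Where $r$ is large, let $Z_j(x,t)\in T_xM$ be the endpoint of the lift, through $\exp_x$, of the loop $Z(x,t)$ traversed $j$ times. Define $X_0=\sum_jc_jZ_j$. In the local picture above,
$$
X_0(y)=\sum_{j=0}^{20}c_j\,\exp_y^{-1}\big(\gamma^j(y)\big).
$$

We work in the rescaled coordinates. Set $V_1=\gamma-\mathrm{id}$ and $V_{q+1}=V_q+\gamma-\Phi^{V_q}$. If $V=O(\delta)$ and $E=O(\delta^{q+1})$, then $\Phi^{V+E}=\Phi^V+E+O(\delta^{q+2})$. By~\eqref{gamma} and induction, $V_q=O(\delta)$ and $\Phi^{V_q}=\gamma+O(\delta^{q+1})$. Let $V=V_{20}$ and let $\phi_\sigma$ be its flow, so that $\phi_j=\gamma^j+O(\delta^{21})$ for $0\le j\le20$.

By Taylor's formula, if the $21$st derivative of a function $P(\sigma)$ is $O(\delta^{21})$, then $\sum_jc_jP(j)=P'(0)+O(\delta^{21})$. For $P(\sigma)=\phi_\sigma^*\tilde g$, using $\gamma^*\tilde g=\tilde g$ and $\sum_jc_j=0$, this gives
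$$
\LL_V\tilde g=O(\delta^{21}).
$$
We also apply it to $P(\sigma)=\exp_y^{-1}(\phi_\sigma(y))$, and to the derivative of this expression with respect to the time of the Ricci flow. Since $P'(0)=V(y)$ does not depend on the metric, we get
$$
X_0=V+O(\delta^{21}),\qquad\partial_tX_0=O(\delta^{21}).
$$
Consequently $\LL_{X_0}\tilde g=O(\delta^{21})$, $\Phi^{X_0}=\gamma+O(\delta^{21})$, $X_0=O(\delta)$ and $X_0-Z=O(\delta^2)$. Scaling back, $X_0$ satisfies all the required estimates where $r$ is large.

Finally, put $X=\chi(R)X_0$, where the cutoff $\chi$ equals $1$ near $0$ and has sufficiently small support. Within bounded distance of the set $\{\chi(R)\ne1\}$ the function $r$ is bounded, so the estimates hold there too.
\end{proof}

\subsection*{Absence of monodromy}
We now prove part (2) of Theorem~\ref{loops}. Let $U=\{R_\infty<\eps\}$. The set $\DD_\eps$ is open and its projection onto $U$ has half--lines as fibers, so this projection is a homotopy equivalence. Hence $\ZZ$ is the pull--back of a covering of $U$.

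Let $G\supset U$ be the open set of the points of $M$ having a neighborhood $O$ such that this covering is trivial over $O\cap U$. By Lemma~\ref{capacity}, the transition function between two such trivializations is constant on $O'\cap U$, for each component $O'$ of the overlap. Therefore the covering extends to $G$. As $M$ is simply connected, it is enough to show that the closed set $S=M\setminus G$ is empty.

Suppose it is not, and let $\rho=\inf_SR_\infty\ge\eps$. We call $(z,s)$ {\em $j$--pinched} if
$$
z\in S,\qquad s\le-j,\qquad R(z,s+j)<\rho+1/j .
$$
Set $\kappa=\iota/100$ and, for a given time $s$, let $G_\eta=\{x:d_s(x,S)>\eta\}\subset G$.

\begin{lemma}\label{local}
There are $0<\eta_1<\eta_0<\kappa$ and $j\ge1$ such that, for every $j$--pinched $(z,s)$,
\begin{enumerate}
\item[(a)] $B_s(z,\kappa)$ meets $G_{\eta_0}$;
\item[(b)] any two points of $B_s(z,5\kappa)\cap G_{\eta_0}$ are joined by a path in $B_s(z,10\kappa)\cap G_{\eta_1}$;
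\item[(c)] every closed path in $B_s(z,20\kappa)\cap G_{\eta_1}$ has trivial monodromy.
\end{enumerate}
\end{lemma}

\begin{proof}
Take any sequence of $j$--pinched points $(z_j,s_j)$ with $j\to\infty$. A subsequence of $(M,g(s_j+t),z_j)$ converges to a flow $(N,g(t),z)$, $t\in\RR$, with $R(z,t)=\rho$ for all $t$. Letting the later time tend to $+\infty$ in~\eqref{harnint}, we see that $R\le\rho$ on $N\times\RR$. By Lemma~\ref{eternal}, $\Sigma=\{R(\cdot,0)=\rho\}$ is a closed submanifold of codimension $m\ge2$. We may assume that $S$ converges, in the local Hausdorff sense, to a closed set $S_\infty\subset N$. Since $R\ge\rho$ on $S$ at all times, $S_\infty\subset\Sigma$. So the complement of $S_\infty$ in any ball of $(N,g(0))$ is dense and connected. Arguing by contradiction, this gives first $\eta_0$ as in (a), and then $\eta_1$ as in (b), for all large $j$.

Suppose that (c) fails for this $\eta_1$ along such a sequence. Transplanted to $N$, the offending paths lie in a fixed compact connected smooth domain of $B(z,\iota)\setminus S_\infty$. Its fundamental group is finitely generated. Hence, after passing to a subsequence, one fixed closed path $\alpha$ in this domain has nontrivial monodromy for every $j$. We perturb $\alpha$ so that it misses $\Sigma$. Being contractible in $N$, it lifts to a closed path in $\RR^{n-m}\times(N_1\setminus\{p\})$, where $p$ is the maximum point of $R$ on $N_1$. Any fixed homotopy in this set projects to $N\setminus S_\infty$, and so it transplants into $G$ for large $j$.

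If $m\ge3$, the set is simply connected and we have a contradiction. If $m=2$, then $N_1$ is a cigar, and $\alpha$ is freely homotopic to a multiple of a circle of the cigar, which we can take as far from the tip as we like. The length of these circles is bounded, the curvature near them tends to zero, and their holonomy tends to the identity. Fix a far one and let $j$ be large. By the first inequality in~\eqref{sep}, a section of $\ZZ$ continued along the circle at time $s_j$ returns within distance $\iota$ of its initial value. By the second inequality it returns to the same value. So the monodromy is trivial, again a contradiction.
\end{proof}

Fix $j$ as in the lemma. Choose $y\in S$, a time $t_1$ and a contractible neighborhood $O$ of $y$ such that $R(\cdot,t_1)\le\rho+1/(2j)$ on $O$. Let $\alpha$ be any closed path in $O\cap U$. At some time, the maximum of $R$ along $\alpha$ is less than $\eps$. Hence, by~\eqref{harnint}, we can choose $s$ so negative that $d_s(\alpha,S)>1$, and that $(z,s)$ is $j$--pinched for every $z\in S$ with $d_s(z,O)\le1$.

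Fill $\alpha$ with a singular disc in $O$, triangulated so that each triangle has $g(s)$--diameter less than $\kappa$. We modify its $1$--skeleton as follows. Using (a), we move each vertex not in $G_{\eta_0}$ by less than $2\kappa$ into $G_{\eta_0}$. Using (b), we replace each edge which comes within $\kappa$ of a point $z\in S$ by a path in $B_s(z,10\kappa)\cap G_{\eta_1}$ joining the new vertices. The path $\alpha$ is not changed.

A triangle at distance greater than $\kappa$ from $S$ is unchanged and lies in $G$. If a triangle comes within $\kappa$ of some $z\in S$, its new boundary lies in $B_s(z,20\kappa)\cap G_{\eta_1}$, and (c) applies. Thus the monodromy is trivial around every triangle, hence along $\alpha$. So the covering is trivial over the connected set $O\cap U$, that is, $y\in G$. This contradiction proves part (2).

\subsection*{Exact Killing fields}
The decay of $\LL_Yg$ does not by itself force a bounded solution of~\eqref{vec} to be Killing, as the field $\nabla f$ on the cigar shows. It does if the orbits almost close up.

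\begin{lemma}\label{liouville}
Let $Y$ be a bounded solution of~\eqref{vec} on $M\times(-\infty,0]$ such that
\begin{equation}\label{hyp}
|\LL_Yg|\le Cr^{-4}\qquad\text{and}\qquad d_t\big(\Phi^Y(x),x\big)\le Cr^{-18}.
\end{equation}
Then $\LL_Yg=0$.
\end{lemma}

\begin{proof}
Let $h=\LL_Yg$. The hypotheses hold for $-Y$ as well, so it suffices to prove that $h\le0$. By Lemma~\ref{barrier}, there is a least $\theta\ge0$ such that $H=\theta\,\Ric-h\ge0$. Assume $\theta>0$.

For every $i\ge1$, the solution $\Ric-iH$ of~\eqref{lich} cannot be bounded above by $(2C_*)^{-1}r^{-3}g$. Otherwise Lemma~\ref{barrier} would give $H\ge\Ric/(2i)$, against the minimality of $\theta$. So there are unit vectors $v_i$, at points $(x_i,t_i)$, such that
$$
\Ric(v_i,v_i)>i\,H(v_i,v_i)+\frac{r(x_i,t_i)^{-3}}{2C_*}.
$$
For $i\ge2/\theta$ it follows that
$$
C\,r(x_i,t_i)^{-4}\ge h(v_i,v_i)\ge\frac\theta2\,\Ric(v_i,v_i)\ge\frac{\theta}{4C_*}\,r(x_i,t_i)^{-3}.
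$$
Hence $r(x_i,t_i)$ is bounded, $\Ric(v_i,v_i)\ge c$ and $H(v_i,v_i)\to0$.

Pass to a limit $(N,g(t))$, $t\le0$, of $(M,g(t_i+t),x_i)$. By interior estimates the fields converge too, and we keep the names $Y$ and $H$. The limit is an ancient solution, and~\eqref{hyp} holds on it with its own curvature scale. At time $0$ there is a vector $v\in\ker H$ with $\Ric(v,v)>0$.

By the strong maximum principle, $\ker H(t)$ is a constant parallel subbundle for $t$ below some $t_0$. For $t\le t_0$ the universal cover of $N$ then splits as a product of Ricci flows $N'\times N''$, with $TN'=\ker H$. The splitting persists up to time $0$ and $v$ is tangent to $N'$, so $N'$ is not flat. From now on $t\le t_0$. The scalar curvature $R'$ of $N'$ is the trace of $\Ric$ on $\ker H$, so it descends to a positive function on $N$. We set $\psi=-\log R'$.

On each slice $N'\times\{q\}$, the tangential part $Y'$ of $Y$ satisfies $\LL_{Y'}g'=\theta\,\Ric'=-\frac\theta2\,\partial_tg'$. Applying the linearization of the scalar curvature to both sides, we get $Y(R')=-\frac\theta2\,\partial_tR'$. Together with the Harnack inequality~\eqref{harn} on $N'$, this gives
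\begin{equation}\label{psi}
Y(\psi)=-\frac\theta2\,\partial_t\psi\ge\frac\theta2\,|\nabla\psi|^2 .
\end{equation}
As $Y$ is bounded, $|\nabla\psi|\le C$ and $|\partial_t\psi|\le C|\nabla\psi|$. So $R'$ varies by a bounded factor on unit parabolic balls. Interior estimates for the evolution equation of the curvature of $N'$, regarded as a linear equation, now give $|\nabla^lR'|\le C_lR'$. Thus all spatial derivatives of $\psi$ are bounded.

Integrate~\eqref{psi} along the integral curve $\sigma\mapsto x(\sigma)$ of $Y$ from $x$ to $\Phi^Y(x)$. Since $|\nabla\psi|$ is bounded and Lipschitz,
$$
c\,|\nabla\psi|^3(x)\le\frac\theta2\int_0^1|\nabla\psi|^2(x(\sigma))\,d\sigma\le\psi(\Phi^Y(x))-\psi(x)\le Cr^{-18}.
$$
Therefore $|\nabla\psi|\le Cr^{-6}$. Interpolating with the bound on $\nabla^3\psi$, we get $|\nabla^2\psi|\le Cr^{-3}$, and so $|(\partial_t-\Delta)\psi|\le Cr^{-3}$. Fix $x\in N$ and write $\nu_s=\nu_{x,t_0;s}$. By Lemma~\ref{tail}, applied to $N$,
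$$
\int_N\psi(\cdot,s)\,d\nu_s\le\psi(x,t_0)+C\int_0^\infty(1+\tau)^{-3/2}\,d\tau<\infty
$$
uniformly in $s<t_0$. On the other hand $R'\le r^{-2}$, so Jensen's inequality and the same lemma give
$$
\int_N\psi(\cdot,s)\,d\nu_s\ge-\log\int_Nr(\cdot,s)^{-2}\,d\nu_s\ge\log(t_0-s)-C .
$$
This is a contradiction as $s\to-\infty$. Hence $\theta=0$.
\end{proof}

We can now prove part (1) of Theorem~\ref{loops}. Let $X$ be given by Lemma~\ref{approx}. Then $E=\partial_tX-\Delta X-\Ric(X)$ satisfies $|E|\le Cr^{-20}$. For $s<0$, let $Y_s$ be the bounded solution of~\eqref{vec} on $[s,0]$ which equals $X$ at time $s$. We have $(\partial_t-\Delta)|Y_s-X|\le|E|$ in the weak sense, so by Lemma~\ref{tail}
$$
|Y_s-X|(x,t)\le C\int_0^\infty\big(r(x,t)^2+\tau\big)^{-10}\,d\tau\le C\,r(x,t)^{-18}.
$$
Letting $s\to-\infty$ along a subsequence, we obtain a bounded ancient solution $Y$ of~\eqref{vec}. On $B_t(x,1)\times[t-1,t]$ the curvature scale is at least $r(x,t)/2$, so interior estimates yield
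$$
|Y-X|+|\nabla(Y-X)|\le Cr^{-18}.
$$
By Lemma~\ref{approx} and Gronwall's inequality, $Y$ satisfies~\eqref{hyp}. Lemma~\ref{liouville} gives $\LL_Yg=0$, and then $\partial_tY=0$ by~\eqref{vec}. The estimate $|Y-Z|+|\nabla Y|\le C/r$ is inherited from $X$, and it shows that $Y\not\equiv0$ because $|Z|\ge2\iota$. Finally, for every $t\le0$,
$$
d_0\big(\Phi^Y(x),x\big)\le d_t\big(\Phi^Y(x),x\big)\le C\,r(x,t)^{-18}.
$$
By Lemma~\ref{capacity}, the right--hand side tends to zero as $t\to-\infty$ for almost every $x$. Thus $\Phi^Y$ is the identity, and Theorem~\ref{loops} is proved.

\subsection*{Conclusion}
Assume that $M$ is simply connected and that all flat limits are isometric to $F$. Write $F=\RR^{n-k}\times K$, where $K$ contains no line. If $K$ were noncompact, a pointed limit of $F$ along a ray of $K$ would split off $\RR^{n-k+1}$. This is impossible, since by a diagonal argument such a limit is again a flat limit. So $K$ is a compact flat manifold, and we may assume $k\ge1$. By Bieberbach's theorem, its holonomy group is finite and the translations in $\pi_1(K)$ form a lattice $\Lambda$ of rank $k$.

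Fix a basis of $\Lambda$. Choose $L$ larger than the lengths of the basis vectors and different from the length of every element of $\Lambda$. Choose $b>0$ so that $\|A-\mathrm{Id}\|>2b$ for every nontrivial element $A$ of the holonomy group. Let $\ZZ$ be the set of loops, based in $\DD_\eps$, whose length is at most $L$ and whose holonomy $A$ satisfies $\|A-\mathrm{Id}\|\le b$.

Along a sequence converging to $F$, these loops subconverge to nonzero vectors of $\Lambda$ shorter than $L$. Conversely, by the implicit function theorem, each such vector is a limit of loops in $\ZZ$. Hence, for $\eps$ small, every point of $\DD_\eps$ carries an element of $\ZZ$, and both defining inequalities are strict. Moreover, these loops have no conjugate points. Thus $\ZZ\to\DD_\eps$ is a proper surjective local homeomorphism, so it is a system of loops. By Theorem~\ref{loops} and~\eqref{sep}, it is a union of finitely many loop fields.

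Fix a sequence converging to $F$. After passing to a subsequence, $k$ of these fields, $Z_1,\dots,Z_k$, converge to parallel vector fields on $F$ which coincide with the chosen basis at the base point. So $K$ has trivial holonomy, that is, $K=\RR^k/\Lambda$ is a torus.

Let $Y_1,\dots,Y_k$ be the corresponding Killing fields. They do not depend on time, and for $(x,t)\in\DD_\eps$
$$
\big|[Y_i,Y_l](x)\big|_{g(0)}\le\big|[Y_i,Y_l](x)\big|_{g(t)}\le C/r(x,t).
$$
By Lemma~\ref{capacity}, they commute. Since their time--one maps are the identity, they generate an isometric action of $\RR^k/\mathbb Z^k$. Along our sequence, this action converges to the free action of the torus on $F$, so it is effective. The proof of Theorem~\ref{main} is complete.

\begin{rem}
The uniqueness of the flat limit was used only in this last step, and Theorem~\ref{loops} applies in other situations. For instance, suppose that every flat limit is of the form $\RR^{n-1}\times\SS^1$, with circles of varying but bounded length. For small $\eps$, the two shortest loops at each point of $\DD_\eps$ form a system. Hence, if $M$ is simply connected, it carries an isometric circle action.
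\end{rem}

\section{Proof of Theorem~\ref{onepoint} and of the corollaries}

Assume the hypotheses of Theorem~\ref{onepoint}. Let $a=\sqrt{c/2}$ and $\Omega_t=B_t(x_0,a|t|)$. Applying~\eqref{harnint} between the times $t$ and $t/2$, we get $R(\cdot,t)\le Ce^{ct/4}$ on $\Omega_t$. Going backward in time, the distance from $x_0$ to a point of $\Omega_t$ therefore increases with speed at most $C|t|e^{ct/4}$. For very negative $t$ this is less than $a$, so $\Omega_t\subset\Omega_s$ for all $s\le t$, and
$$
g(t)\le g(s)\le\big(1+Ce^{ct/4}\big)\,g(t)\qquad\text{on }\Omega_t .
$$
Let $\Omega$ be the union of these nested sets. By interior estimates, the derivatives of the curvature also decay exponentially on compact subsets of $\Omega$. Hence $g(s)$ converges smoothly on $\Omega$, as $s\to-\infty$, to a complete flat metric. With this metric, $\Omega$ is the pointed limit of $(M,g(s),x_0)$, so it is the cylinder $\RR^{n-k}\times\TT^k$.

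Given $r_0$, choose $\eps$ so small that $r\ge r_0$ on $\DD_\eps$, and let $(x,t)\in\DD_\eps$. For very negative $s$, both $r(x,s)$ and $r(x_0,s)$ are at least $r_0$. By~\cite[Lemma~8.3(b)]{perel}, $d_s(x,x_0)$ then increases backward in time with speed at most $C/r_0$. If $r_0$ is large this is less than $a/2$, so $x\in\Omega$.

Let $w_1,\dots,w_k$ be a basis of the lattice of $\TT^k$, regarded as parallel fields on $\Omega$. For $x$ in a compact subset of $\Omega$ and $s$ very negative, there is a unique loop at $(x,s)$ close to $w_i(x)$. Continue it forward in time, keeping the base point fixed, as long as $R(x,t)<\eps$. Since $\Ric\ge0$, its length does not increase, so it stays between $2\iota$ and $|w_i|$. If $r_0$ is large, the loop never has conjugate points, so the continuation exists, is unique and depends continuously on $(x,t)$. In this way we obtain loop fields $Z_1,\dots,Z_k$ on $\DD_\eps$.

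Part (1) of Theorem~\ref{loops} gives Killing fields $Y_1,\dots,Y_k$, which converge to $w_1,\dots,w_k$ along $(M,g(t),x_0)$. As at the end of the previous section, they commute and generate an effective action of $\TT^k$. This proves Theorem~\ref{onepoint}.

\medskip

Corollary~\ref{corsteady} is Theorem~\ref{main} for the flow generated by the soliton, whose time slices are all isometric to $(M,g)$.

As for Corollary~\ref{corrank}, a torus acting effectively and isometrically on a compact positively curved $n$--manifold has dimension at most $(n+1)/2$, by a theorem of Grove and Searle~\cite{grosea}. If $M$ is noncompact, we carry out the soul construction of Cheeger and Gromoll~\cite{chegro} with all the rays issuing from one orbit. The soul is then invariant, and it is a point because the curvature is positive. The isotropy representation at this point embeds $\TT^k$ in $SO(n)$, hence $k\le n/2$.

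\begin{thebibliography}{99}

\bibitem{bkn} I.~Bakas, S.~Kong and L.~Ni, \emph{Ancient solutions of Ricci flow on spheres and generalized Hopf fibrations}, J. Reine Angew. Math. \textbf{663} (2012), 209--248.

\bibitem{bamlai} R.~H.~Bamler and Y.~Lai, \emph{Cylindrical Ricci flows and the PDE-ODI principle}, arXiv:2611.29246.

\bibitem{bbll} T.~Bourni, T.~Buttsworth, R.~Lafuente and M.~Langford, \emph{Ancient Ricci flows of bounded girth}, arXiv:2302.04964.

\bibitem{breharn} S.~Brendle, \emph{A generalization of Hamilton's differential Harnack inequality for the Ricci flow}, J. Differential Geom. \textbf{82} (2009), 207--227.

\bibitem{bre13} S.~Brendle, \emph{Rotational symmetry of self-similar solutions to the Ricci flow}, Invent. Math. \textbf{194} (2013), 731--764.

\bibitem{bre20} S.~Brendle, \emph{Ancient solutions to the Ricci flow in dimension 3}, Acta Math. \textbf{225} (2020), 1--102.

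\bibitem{bds} S.~Brendle, P.~Daskalopoulos and N.~Sesum, \emph{Uniqueness of compact ancient solutions to three-dimensional Ricci flow}, Invent. Math. \textbf{226} (2021), 579--651.

\bibitem{brenaff} S.~Brendle and K.~Naff, \emph{Rotational symmetry of ancient solutions to the Ricci flow in higher dimensions}, Geom. Topol. \textbf{27} (2023), 153--226.

\bibitem{cmm} G.~Catino, C.~Mantegazza and L.~Mazzieri, \emph{Locally conformally flat ancient Ricci flows}, Anal. PDE \textbf{8} (2015), 365--371.

\bibitem{cll} P.-Y.~Chan, Y.~Lai and M.-C.~Lee, \emph{Higher-dimensional flying wing steady Ricci solitons}, arXiv:2510.23005.

\bibitem{cfg} J.~Cheeger, K.~Fukaya and M.~Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. \textbf{5} (1992), 327--372.

\bibitem{chegro} J.~Cheeger and D.~Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. \textbf{96} (1972), 413--443.

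\bibitem{chenzhu} B.-L.~Chen and X.-P.~Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. \textbf{74} (2006), 119--154.

\bibitem{chow} B.~Chow et al., \emph{The Ricci flow: techniques and applications. Part II}, Math. Surveys Monogr., vol.~144, Amer. Math. Soc., 2008.

\bibitem{dhs} P.~Daskalopoulos, R.~S.~Hamilton and N.~Sesum, \emph{Classification of ancient compact solutions to the Ricci flow on surfaces}, J. Differential Geom. \textbf{91} (2012), 171--214.

\bibitem{fang} H.~Fang, \emph{$O(3)$-symmetry of four-dimensional steady Ricci solitons}, arXiv:2610.36563.

\bibitem{fateev} V.~A.~Fateev, \emph{The sigma model (dual) representation for a two-parameter family of integrable quantum field theories}, Nuclear Phys. B \textbf{473} (1996), 509--538.

\bibitem{gelvie} V.~Gelfreich and A.~Vieiro, \emph{Interpolating vector fields for near identity maps and averaging}, Nonlinearity \textbf{31} (2018), 4263--4289.

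\bibitem{grosea} K.~Grove and C.~Searle, \emph{Positively curved manifolds with maximal symmetry-rank}, J. Pure Appl. Algebra \textbf{91} (1994), 137--142.

\bibitem{ham4} R.~S.~Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. \textbf{24} (1986), 153--179.

\bibitem{hamsurf} R.~S.~Hamilton, \emph{The Ricci flow on surfaces}, Contemp. Math. \textbf{71} (1988), 237--262.

\bibitem{hamharn} R.~S.~Hamilton, \emph{The Harnack estimate for the Ricci flow}, J. Differential Geom. \textbf{37} (1993), 225--243.

\bibitem{hameter} R.~S.~Hamilton, \emph{Eternal solutions to the Ricci flow}, J. Differential Geom. \textbf{38} (1993), 1--11.

\bibitem{hamcomp} R.~S.~Hamilton, \emph{A compactness property for solutions of the Ricci flow}, Amer. J. Math. \textbf{117} (1995), 545--572.

\bibitem{laiwing} Y.~Lai, \emph{A family of 3D steady gradient solitons that are flying wings}, J. Differential Geom. \textbf{126} (2024), 297--328.

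\bibitem{lai} Y.~Lai, \emph{$O(2)$-symmetry of 3D steady gradient Ricci solitons}, Geom. Topol. \textbf{29} (2025); arXiv:2205.01146.

\bibitem{lp} L.~Lavoyer and L.~T.~Peachey, \emph{Steady gradient Ricci solitons with $O(p)\times O(q)$ symmetry}, arXiv:2509.25081.

\bibitem{perel} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{shar} V.~A.~Sharafutdinov, \emph{The radius of injectivity of a complete open manifold of nonnegative curvature}, Dokl. Akad. Nauk SSSR \textbf{231} (1976), 46--48.

\bibitem{ye} R.~Ye, \emph{On the $l$-function and the reduced volume of Perelman I}, Trans. Amer. Math. Soc. \textbf{360} (2008), 507--531.

\end{thebibliography}

\end{document}
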